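# Tameness of Margulis space-times with parabolics in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choi, Drumm and Goldman proved that a three-dimensional Margulis space-time with parabolics is an open handlebody and has a real projective compactification relative to its cusps. We extend their theorem to flat manifolds of signature $(n+1,n)$. Every proper affine action whose linear part is Anosov in $\mathrm{SO}(n+1,n)$, or relatively Anosov with regular unipotent cusps, has a tame quotient with such a compactification. If the linear part is a positive representation of a free group, with or without cusps, the quotient is an open handlebody. We also give a properness criterion that allows cusps, and cusped examples in every dimension $4k+3$.

## 1. Introduction

Let $V=\mathbb R^{2n+1}$ carry an orientation and a symmetric form $\langle\cdot,\cdot\rangle$ of signature $(n+1,n)$. We study quotients $M=V/\Gamma$ by properly discontinuous affine actions
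$$\gamma x=L_\gamma x+u_\gamma,\qquad L_\gamma\in \mathrm{SO}(n+1,n).$$
We call $M$ *tame* if it is diffeomorphic to the interior of a compact manifold.

### Previous results

For $n=1$ and $\Gamma$ free of finite rank, $M$ is an open handlebody. Without parabolics this is due to Choi–Goldman [CG] and Danciger–Guéritaud–Kassel [DGK1]. With parabolics it is the main theorem of Choi–Drumm–Goldman [CDG], who also construct a projective compactification relative to the cusps and give a properness criterion. Danciger, Guéritaud and Kassel found fundamental domains bounded by crooked planes when there are no parabolics [DGK2], and have announced the case with parabolics. Choi [Ch] recently proved stability under deformation. All of these results are three-dimensional.

For every odd $n$, proper actions of free groups exist by Abels–Margulis–Soifer [AMS]. Properness criteria are known for convex cocompact Fuchsian linear part [GLM] and for Anosov linear part [GT]. To my knowledge, the topology of $M$ for $n>1$ was known only for particular constructions without parabolics: those of Smilga [Sm], and the strip deformations of Burelle–Žager Korenjak [BZ]. The latter authors ask whether their construction gives all proper deformations of a positive Anosov representation, and note that this would prove all those quotients tame.

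### Statement of results

Throughout, $\Gamma$ is torsion-free, non-elementary, and hyperbolic relative to infinite cyclic subgroups $\langle\theta_1\rangle,\dots,\langle\theta_m\rangle$, where $m\ge0$. Let $\Lambda$ be its Bowditch boundary. We write $\gamma_k\to(a,b)$ if $\gamma_k\to a\in\Lambda$ and $\gamma_k^{-1}\to b\in\Lambda$.

**Definition.** A representation $L:\Gamma\to\mathrm{SO}(n+1,n)$ is *admissible* if it satisfies two conditions.

1. It is relatively $P_n$-Anosov [ZZ]. That is, $\Lambda$ embeds continuously and equivariantly in the space of isotropic $n$-planes, distinct points satisfy $a\oplus b^\perp=V$, and $\gamma_k\to(a,b)$ implies $L_{\gamma_k}W\to a$ for every $n$-plane $W$ transverse to $b^\perp$.
2. Each $L_{\theta_i}$ is unipotent with a single Jordan block.

The following representations are admissible.

- All $P_n$-Anosov representations of such groups with $m=0$.
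- The linear part of every three-dimensional Margulis space-time with finitely generated free fundamental group of rank at least $2$. It is discrete and faithful in $\mathrm{SO}(2,1)$ by [FG].
- All *positive* representations. Here $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ is a finitely generated Fuchsian group, possibly with cusps. Positivity means that a continuous equivariant map from $\Lambda$ to the complete flags of $V$ takes cyclically ordered tuples to positive tuples in the sense of Fock and Goncharov. Admissibility is [CZZ, Theorems 1.2 and 1.4].

Let $\overline V=V\sqcup\mathbb S$ be the closed hemisphere of rays in $V\times[0,\infty)$, so that $\mathbb S$ is the sphere of directions of $V$. For an isotropic $n$-plane $a$, the orientation of $V$ orients the line $a^\perp/a$ (see §2). Let $Z_a\subset a^\perp$ be the closed positive half-space, and let $\zeta_a\subset\mathbb S$ be its set of directions. Put
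$$\Omega=\overline V\setminus\bigcup_{a\in\Lambda}\zeta_a .$$

**Theorem A.** *Let $\Gamma$ act properly on $V$ with admissible linear part, and let $M=V/\Gamma$. For one of the two orientations of $V$, the following hold.*

1. *$\Gamma$ acts freely and properly on $\Omega$. The quotient $N=\Omega/\Gamma$ is a real projective manifold with totally geodesic boundary and interior $M$. It is the union of a compact part and $m$ disjoint closed cusps, each diffeomorphic to $S^1\times D^{2n-1}\times[0,\infty)$.*
2. *$N$ is the complement of $m$ disjoint boundary circles in a compact smooth manifold $\overline N$, which is homeomorphic to the compact part of $N$. In particular, $M$ is tame.*
3. *Suppose $\Gamma$ is free of rank $r$. If $n=1$, or $L$ is positive, or $\Lambda$ has Hausdorff dimension less than $n-2$ in the Grassmannian, then $\overline N$ is diffeomorphic to the handlebody $\natural^r(S^1\times D^{2n})$.*

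The case $n=1$ gives Theorem 1.1 and Corollary 1.2 of [CDG], which we do not use. The cases $n>1$ are new even without cusps. They establish the tameness sought in [BZ], independently of whether every proper deformation is a strip deformation. Parts 1 and 2 do not require $\Gamma$ to be free. I do not know whether part 3 holds for every admissible representation of a free group.

For loxodromic $\gamma$, let $\ell(\gamma)$ be its translation length and $\alpha(\gamma)$ its Margulis invariant (see §2).

**Theorem B.** *An affine action with admissible linear part is proper if and only if, for one of the orientations of $V$, we have $\alpha(\gamma)\to+\infty$ as $\ell(\gamma)\to\infty$.*

This extends the criteria of [GLM, GT] to groups with cusps. For $n=1$ it replaces the three conditions of [CDG, Criterion 1.1] by one that does not involve parabolic elements.

**Theorem C.** *Let $n$ be odd, and let $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ be discrete and free of finite rank at least $2$, possibly with cusps. Its irreducible representation in $\mathrm{SO}(n+1,n)$ is the linear part of a proper affine action.*

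For $n=1$ this is due to Drumm [Dr]. For groups without cusps see [Z, BZ].

### Method and credits

The half-spheres $\zeta_a$ were introduced for $n=1$ in [CG]. Stecker–Treib [ST], and independently Danciger–Guéritaud–Kassel, used them in higher dimensions for linear Anosov actions on $\mathbb S$. Our task is to control the action on all of $\overline V$, including the cusps.

As in [CDG, §4], the key estimate is that the neutral part of a translation dominates its contracting part. We prove it by cutting a group element at its largest cusp excursion (§3). Collapsing each $\zeta_a$ to a point then gives a convergence action (§4). We analyse its ends through conical and bounded parabolic points, following Beardon–Maskit and Tukia [Tu] (§§5–6). Section 7 identifies the handlebody, and §8 proves Theorem C.

## 2. Preliminaries

### Relative hyperbolicity

The group $\Gamma$ acts properly by isometries on a proper geodesic hyperbolic space $X$ with boundary $\Lambda$. For a Fuchsian group, one can take the convex hull of the limit set. Fix $o\in X$, and let $\ell$ denote stable translation length on $X$. We use the following standard facts [Bo, Tu].

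**(H1)** Every sequence of distinct elements has a subsequence with $\gamma_k\to(a,b)$. Then $\gamma_k\to a$ locally uniformly on $\Lambda\setminus\{b\}$. If $a\ne b$, then $\gamma_k$ is eventually loxodromic, its fixed points satisfy $(\gamma_k^+,\gamma_k^-)\to(a,b)$, and $\ell(\gamma_k)\to\infty$.

**(H2)** The parabolic points form $m$ orbits $\Gamma p_i$. The stabilizer $\langle\theta_i\rangle$ of $p_i$ acts cocompactly on $\Lambda\setminus\{p_i\}$, and $\theta_i^t\to(p_i,p_i)$ as $|t|\to\infty$. Parabolic points are not conical: if $q$ is parabolic and $\gamma_k\to(a,b)$, then $\gamma_kq\to a$.

**(H3)** There is an invariant, locally finite family of disjoint open horoballs, one at each parabolic point, whose complement lies within some distance $R_0$ of $\Gamma o$. A ray that stays in a horoball converges to its centre.

**(H4)** A set of pairs is relatively compact in the space $\Lambda^{(2)}$ of distinct pairs if and only if the geodesic lines joining them all meet a fixed ball.

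### Neutral vectors

Fix a Euclidean norm $|\cdot|$ with an orthonormal basis in which the form is diagonal with entries $\pm1$. Admissibility implies:
$$\gamma_k\to(a,b),\quad c_k\to c\neq b\ \text{ in }\Lambda\quad\Longrightarrow\quad \min_{v\in c_k,\ |v|=1}|L_{\gamma_k}v|\to\infty. \tag{2.1}$$
Indeed, the middle singular value of $L_{\gamma_k}$ is $1$. By [CZZ, Lemma 2.2], the $n$-th singular value tends to infinity, and the least expanded $(n+1)$-plane tends to $b^\perp$, which is transverse to $c$.

Let $a,b$ be transverse isotropic $n$-planes, with dual bases $(e_i)$ and $(f_i)$. Let $\nu(a,b)\in a^\perp\cap b^\perp$ be the vector with $\langle\nu,\nu\rangle=1$ for which $(e_1,\dots,e_n,\nu,f_1,\dots,f_n)$ is positively oriented. It is independent of the bases, continuous, and $\mathrm{SO}(n+1,n)$-equivariant. Moreover,
$$V=a\oplus\mathbb R\nu(a,b)\oplus b,\qquad \nu(b,a)=(-1)^n\nu(a,b).$$
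The $f_i$ are determined modulo $a^\perp$ by the $e_i$, so the class of $\nu(a,b)$ in $a^\perp/a$ does not depend on $b$. Thus $\tau_a=\langle\cdot,\nu(a,b)\rangle$ is a well-defined functional on $a^\perp$, and we set
$$Z_a=\{v\in a^\perp:\tau_a(v)\ge0\}.$$
If $n$ is odd, then $\tau_a=-\tau_b$ on the line $a^\perp\cap b^\perp$. Hence the sets $\zeta_a$, $a\in\Lambda$, are pairwise disjoint.

For loxodromic $g$, put $\nu_g=\nu(g^+,g^-)$. By (2.1), the eigenvalues of $L_g$ have modulus greater than $1$ on $g^+$ and less than $1$ on $g^-$. Also $L_g\nu_g=\nu_g$. So $g$ preserves an affine line, its *axis*, and translates it by $\alpha(g)\nu_g$, where
$$\alpha(g)=\langle gx-x,\nu_g\rangle\qquad\text{for any }x\in V.$$
This is a conjugacy invariant. It satisfies $\alpha(g^k)=k\alpha(g)$ for $k>0$, and $\alpha(g^{-1})=(-1)^{n+1}\alpha(g)$. Reversing the orientation of $V$ changes its sign.

The next lemma is the opposite sign lemma of Margulis and of [AMS].

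**Lemma 2.1.** *If the action is proper, then $n$ is odd, and all Margulis invariants are nonzero and have the same sign.*

*Proof.* If $\alpha(g)=0$, then $g$ has a fixed point, which is impossible.

Let $g,h$ be loxodromic with disjoint fixed sets in $\Lambda$. The affine spaces $\mathrm{axis}(g)+g^+$ and $\mathrm{axis}(h)+h^+$ meet in a line $x_s=x_0+s\nu(g^+,h^+)$. The coordinates of $x_s$ along the two axes are $s+O(1)$ and $(-1)^ns+O(1)$. Its components in $g^+$ and $h^+$ are $O(1+|s|)$.

Suppose $(-1)^n\alpha(g)\alpha(h)>0$. Take $s=i\alpha(g)$ and $j=\lfloor(-1)^ns/\alpha(h)\rfloor$, with $i\to+\infty$. Then $g^{-i}x_s$ and $h^{-j}x_s$ stay bounded. The elements $h^{-j}g^i$ are distinct, so this contradicts properness.

Thus $(-1)^n\alpha(g)\alpha(h)<0$. Three loxodromics with pairwise disjoint fixed sets show that $n$ is odd. Any two loxodromics can be compared with a common third, so all signs agree. ∎

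## 3. The neutral translation dominates

In §§3–4 we assume one of the following.

- **(P)** The action is proper and all Margulis invariants are positive.
- **(M)** $\alpha(\gamma)\to+\infty$ as $\ell(\gamma)\to\infty$.

In both cases $\alpha>0$, $n$ is odd, and no $\theta_i$ fixes a point of $V$. This is clear under (P). Under (M), the first two claims follow by taking powers and inverses. For the third, suppose $\theta_ix=x$, and choose $f\in\Gamma$ with $f^{-1}p_i\ne p_i$. The elements $h_t=\theta_i^tf$ tend to $(p_i,f^{-1}p_i)$, so $\ell(h_t)\to\infty$. But $\alpha(h_t)=\langle x-f^{-1}x,\nu_{h_t}\rangle$ is bounded, contradicting (M).

### Frames

An *$R$-frame* of $\gamma$ is a pair $(a,b)\in\Lambda^{(2)}$ for which there are a geodesic line $\omega$ from $b$ to $a$ and times $s\le s'$ with
$$d_X(\omega(s),o)\le R,\qquad d_X(\omega(s'),\gamma o)\le R.$$
Write $(a',b')=(\gamma^{-1}a,\gamma^{-1}b)$. Both $(a,b)$ and $(a',b')$ lie in a compact subset of $\Lambda^{(2)}$ depending only on $R$. Put
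$$\kappa=\max\big(\|L_\gamma|_{b'}\|,\ \|L_\gamma^{-1}|_a\|\big).$$

**Lemma 3.1.** *Let $\gamma_k\to(a,b')$. For some $R$, all but finitely many $\gamma_k$ have $R$-frames. For any $R$ and any $R$-frames $(a_k,b_k)$, we have $a_k\to a$, $b_k'\to b'$ and $\kappa_k\to0$.*

*Proof.* Choose $a'\ne b'$ and $b\ne a$. Then $(\gamma_ka',b)\to(a,b)$ and $(a',\gamma_k^{-1}b)\to(a',b')$. By (H4), a line from $b$ to $\gamma_ka'$ passes at bounded distance from $o$ and from $\gamma_ko$. It does so in this order for large $k$, since $\gamma_ko\to a\neq b$.

For arbitrary $R$-frames, the Gromov product of $a_k$ and $\gamma_ko$ at $o$ tends to infinity, so $a_k\to a$. Likewise $b_k'\to b'$. Thus $a_k'$ stays away from $b'$, and $b_k$ stays away from $a$. Applying (2.1) to $\gamma_k$ and to $\gamma_k^{-1}$ gives $\kappa_k\to0$. ∎

Given a framed element $\gamma$ and $y=\gamma x$, write
$$x=x^++x^0\nu(a',b')+x^-,\qquad y=y^++y^0\nu(a,b)+y^-,$$
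where $x^+\in a'$, $x^-\in b'$, $y^+\in a$ and $y^-\in b$. These projections are bounded in terms of $R$. Decompose $u_\gamma$ like $y$, and $u_{\gamma^{-1}}$ like $x$. Define
$$A=\langle u_\gamma,\nu(a,b)\rangle,\qquad \delta=1+|u_\gamma^-|+|u_{\gamma^{-1}}^+|.$$
Both are bounded on the set of $R$-frames of a fixed element. We have
$$y^0=x^0+A,\qquad y^-=L_\gamma x^-+u_\gamma^-,\qquad x^+=L_\gamma^{-1}y^++u_{\gamma^{-1}}^+. \tag{3.1}$$
In particular, the point $x=u_{\gamma^{-1}}^+$ has $y^+=0$, and so
$$|x|\le\delta,\qquad |\gamma x-A\nu(a,b)|\le\delta. \tag{3.2}$$

Constants $C$ in this section may depend on $R$.

**Lemma 3.2.** *Given distinct $R$-framed elements $\gamma_k$, there are, after passing to a subsequence, loxodromics $h_k$ with $\ell(h_k)\to\infty$ and*
$$\alpha(h_k)=(1+o(1))A_k+O(\delta_k).$$
*Consequently, all $R$-framed elements satisfy*
$$A\ge-C\delta. \tag{3.3}$$

*Proof.* Assume $\gamma_k\to(a,b')$ and $(a_k,b_k)\to(a,b)$. Choose $f\in\Gamma$ with $c=f^{-1}b'\ne a$, and put $h_k=\gamma_kf$. Then $h_k\to(a,c)$, so $\ell(h_k)\to\infty$ and $\nu_{h_k}\to\nu(a,c)$.

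Compute $\alpha(h_k)$ at the point $f^{-1}x_k$, where $x_k$ is given by (3.2). Since $\langle\nu(a,b),\nu(a,c)\rangle=1$, we obtain the formula. A sequence with $A_k/\delta_k\to-\infty$ would give $\alpha(h_k)<0$, which proves (3.3). ∎

### Parabolic elements

Let $\theta=\theta_i$ and $p=p_i$. Since $\theta$ has no fixed point in $V$, its linear extension to $V\oplus\mathbb R$ is unipotent with a one-dimensional fixed space. It is therefore a single Jordan block.

We may thus identify $V\oplus\mathbb R$ with the polynomials in $z$ of degree at most $2n+1$, so that
$$(\theta P)(z)=P(z+1).$$
There is exactly one invariant subspace of each dimension. Hence $p$, $p^\perp$ and $V\oplus0$ consist of the polynomials of degree at most $n-1$, $n$ and $2n$ respectively. After rescaling the identification, the affine space $V\times\{1\}$ consists of the monic polynomials of degree $2n+1$.

**Lemma 3.3.** *We have $\tau_p(z^n)>0$. For fixed $f,f'\in\Gamma$ and any $R$-frames of $f\theta^tf'$, the ratio $A/\delta$ tends to $+\infty$ as $|t|\to\infty$.*

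*Proof.* The element $\theta^t$ takes $z^{n+1}(z-t)^n$ to $(z+t)^{n+1}z^n$. So there are points $x_t$ and $y_t=f\theta^tf'x_t$ with
$$x_t=O(|t|^n),\qquad y_t=t^{n+1}e+O(|t|^n),\qquad e=L_f(z^n)\in(fp)^\perp.$$
By Lemma 3.1, $a_t\to fp$ and $\kappa_t\to0$. Hence $e^-\to0$ and $e^0\to\mu:=\tau_p(z^n)\ne0$. Now (3.1) gives
$$A=(\mu+o(1))t^{n+1},\qquad \delta=o(|t|^{n+1}).$$
Such frames exist by Lemma 3.1, so (3.3) forces $\mu>0$. Since $n+1$ is even, $A/\delta\to+\infty$. ∎

### The main estimate

**Proposition 3.4.** *Along every sequence of distinct $R$-framed elements, $A/\delta\to+\infty$.*

*Proof.* We may assume $R\ge R_0$.

*Subdivision.* Let $\gamma$ have frame $(a,b)$, with line $\omega$ and times $s\le s'$. Start with $s_0=s$ and $g_0=1$. If $s'\le s_j+1$, put $s_{j+1}=s'$. Otherwise let $s_{j+1}$ be the first time in $[s_j+1,s']$ at which $\omega$ is within $R$ of $\Gamma o$. Choose $g_{j+1}$ with $d_X(g_{j+1}o,\omega(s_{j+1}))\le R$. Stop at the first $J\geq1$ with $s_J=s'$, taking $g_J=\gamma$.

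For $j\le l$, the element $\gamma_{jl}=g_j^{-1}g_l$ has the $R$-frame $(g_j^{-1}a,g_j^{-1}b)$. Denote its invariants by $A_{jl},\delta_{jl},\kappa_{jl}$.

If $s_{j+1}\le s_j+1$, then $\gamma_{j,j+1}$ lies in a fixed finite set. Otherwise $\omega([s_j+1,s_{j+1}))$ lies in a single horoball $H$. Both $g_j^{-1}H$ and $g_{j+1}^{-1}H$ are among the finitely many horoballs within $R+1$ of $o$. So there is a finite set $F$, depending only on $R$, such that
$$\gamma_{j,j+1}\in F\cup\bigcup_iF\langle\theta_i\rangle F. \tag{3.4}$$

*Bounding $\delta$.* The numbers $\kappa_{jl}$ are submultiplicative. By Lemma 3.1 they are uniformly bounded, and they are at most $1/2$ once $l-j$ is large, because $d_X(o,\gamma_{jl}o)\ge l-j-1-2R$. Hence $\kappa_{jl}\le Cq^{\,l-j}$ for some $q<1$.

The cocycle identity gives
$$u_{\gamma_{jl}}=\sum_{k=j}^{l-1}L_{\gamma_{jk}}u_{\gamma_{k,k+1}},\qquad u_{\gamma_{jl}^{-1}}=\sum_{k=j}^{l-1}L_{\gamma_{k+1,l}}^{-1}u_{\gamma_{k,k+1}^{-1}}.$$
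Take the $-$ component of the first sum and the $+$ component of the second. With $D=\max_k\delta_{k,k+1}$, we obtain
$$\delta_{jl}\le1+\sum_{k=j}^{l-1}(\kappa_{jk}+\kappa_{k+1,l})\,\delta_{k,k+1}\le CD. \tag{3.5}$$

*Bounding $A$.* The quantity $A_{jl}=\langle u_{g_l}-u_{g_j},\nu(a,b)\rangle$ is additive. Choose $j$ with $\delta_{j,j+1}=D$. By (3.3) and (3.5),
$$A=A_{0j}+A_{j,j+1}+A_{j+1,J}\ge A_{j,j+1}-CD. \tag{3.6}$$

*Conclusion.* It suffices to show that every sequence as in the statement has a subsequence along which $A/\delta\to+\infty$.

Suppose $D\to\infty$ along a subsequence. By (3.4), we may assume that the maximizing pieces are $f\theta_i^tf'$, with $f,f',i$ fixed and $|t|\to\infty$. Lemma 3.3 gives $A_{j,j+1}/D\to+\infty$. Then (3.5) and (3.6) give the result.

Otherwise $D$ is bounded, and so is $\delta$. Under (P), properness and (3.2) force $|A|\to\infty$, and (3.3) gives the sign. Under (M), Lemma 3.2 gives $A\to+\infty$ along a subsequence. ∎

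## 4. Dynamics on the closed hemisphere

**Proposition 4.1.** *Suppose $\gamma_k\to(a,b')$, and suppose $x_k\to x$ and $\gamma_kx_k\to y$ in $\overline V$. Then $x\in\zeta_{b'}$ or $y\in\zeta_a$.*

*Proof.* By density we may take $x_k\in V$. Put $y_k=\gamma_kx_k$ and $\lambda_k=|x_k|+|y_k|$. Choose $R$-frames, and pass to a subsequence so that they and their pullbacks converge.

Since $A_k=y_k^0-x_k^0\le C\lambda_k$, Proposition 3.4 gives $1\le\delta_k=o(\lambda_k)$. As $\kappa_k\to0$, (3.1) gives, for large $k$,
$$|y_k^-|+|x_k^+|=o(\lambda_k),\qquad x_k^0\le y_k^0. \tag{4.1}$$
In the limiting coordinates,
$$Z_a=\{y^-=0,\ y^0\ge0\},\qquad Z_{b'}=\{x^+=0,\ x^0\le0\}.$$
The second formula uses that $n$ is odd.

Suppose $y\notin\zeta_a$ and $x\notin\zeta_{b'}$. Then
$$|y_k|\le C\big(1+|y_k^-|+\max(-y_k^0,0)\big),\qquad |x_k|\le C\big(1+|x_k^+|+\max(x_k^0,0)\big).$$
By (4.1), either $y_k^0\ge0$ or $x_k^0\le0$ along a subsequence. In the first case $|y_k|=o(\lambda_k)$. Then $\max(x_k^0,0)\le y_k^0=o(\lambda_k)$, so also $|x_k|=o(\lambda_k)$. This contradicts the definition of $\lambda_k$. The second case is symmetric. ∎

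**Proof of Theorem B.** Under (M), Proposition 4.1 shows that the action on $V$ is proper.

Conversely, suppose the action is proper. By Lemma 2.1 we may orient $V$ so that (P) holds. Let $\ell(\gamma_k)\to\infty$. By (H3), after conjugating, a line from $\gamma_k^-$ to $\gamma_k^+$ passes within $R_0$ of $o$. It also passes at bounded distance from $\gamma_ko$, since its image under $\gamma_k$ has the same endpoints. So $(\gamma_k^+,\gamma_k^-)$ is an $R$-frame for a fixed $R$ and large $k$; the reverse order is excluded because $\kappa_k\to0$. For this frame $A_k=\alpha(\gamma_k)$, and Proposition 3.4 gives (M). ∎

In the rest of the proof of Theorem A, we assume (P).

The set $\{(a,x):x\in\zeta_a\}$ is compact, and the $\zeta_a$ are disjoint. Collapsing each $\zeta_a$ to a point therefore gives a compact metrizable $\Gamma$-space
$$Y=\Omega\sqcup\Lambda.$$
Fix a metric $d$ on $Y$. Proposition 4.1 says:
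$$\gamma_k\to(a,b)\quad\Longrightarrow\quad\gamma_k\to a\text{ locally uniformly on }Y\setminus\{b\}. \tag{4.2}$$
In particular, $\Gamma$ acts properly on the open set $\Omega$. It acts freely because it is torsion-free. So $N=\Omega/\Gamma$ is a real projective manifold with totally geodesic boundary.

## 5. The model cusp

Write $\mathbb R^k_+=[0,\infty)\times\mathbb R^{k-1}$. Let $\theta=\theta_i$, $p=p_i$ and $W=\overline V\setminus\zeta_p$. By Proposition 4.1, $\langle\theta\rangle$ acts properly on $W$.

**Proposition 5.1.** *$W/\langle\theta\rangle$ is diffeomorphic to $S^1\times\mathbb R^{2n}_+$.*

*Proof.* We use the polynomial model of §3. By Lemma 3.3, $\zeta_p$ consists of the rays of polynomials of degree at most $n$ whose coefficient of $z^n$ is nonnegative.

The flow $P(z)\mapsto P(z+t)$ preserves $W$. It is proper because $\mathbb Z$ is cocompact in $\mathbb R$, and hence it is free. So $Q=W/\mathbb R$ is a smooth manifold with boundary. Principal $\mathbb R$-bundles are trivial, so $W/\langle\theta\rangle\cong S^1\times Q$. It remains to show that $Q\cong\mathbb R^{2n}_+$.

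*Step 1: a partition of $Q$ into half-spaces.* Let $S_k^\pm$ be the set of rays of polynomials of degree exactly $k$ whose leading coefficient has sign $\pm$. Then
$$Q=\bigsqcup_{k=n}^{2n}H_k,\qquad H_k=(S_k^-\cup S_{k+1}^+)/\mathbb R.$$
We claim that
$$\{P:\ P^{(k-1)}=sz^2-z+s^2\text{ for some }s\ge0\}\cong\mathbb R^k_+$$
is a global smooth slice for the flow on $S_k^-\cup S_{k+1}^+$. Differentiation commutes with the flow, so it suffices to check $k=1$.

A quadratic with positive leading coefficient is determined, up to translation and positive scaling, by its discriminant divided by the square of that coefficient. For $P_s=sz^2-z+s^2$ this invariant is $s^{-2}-4s$, which is a bijection $(0,\infty)\to\mathbb R$. The polynomial $P_0=-z$ represents the single orbit $S_1^-$. Finally, $\det(P_s,P_s',\partial_sP_s)=1+2s^3\ne0$ in the basis $z^2,z,1$. This proves the claim, so $H_k\cong\mathbb R^k_+$.

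*Step 2: moving compact sets into $H_{2n}$.* The set $Q_k=H_k\cup\dots\cup H_{2n}$ is open in $Q$. For $k<2n$, the half-space $H_k$ is a closed submanifold with boundary of $\partial Q_k$.

Let $K\subset Q_k$ be compact. Choose $T$ and a ball $B$ with $K\cap H_k\subset[0,T)\times B$. On $H_k$ take the vector field $\chi\,\partial_s$, where $\chi\ge0$ has compact support and equals $1$ on $[0,T]\times B$. Extend it to a compactly supported field on $Q_k$ tangent to $\partial Q_k$, and by zero to $Q$. Its time-$T$ map $\phi$ takes $H_k$ into $H_k\setminus K$. Therefore $\phi^{-1}(K)\subset Q_{k+1}$.

By induction, every compact subset of $Q$ is carried into the open set $H_{2n}$ by a diffeomorphism of $Q$. So every compact subset has an open neighbourhood diffeomorphic to $\mathbb R^{2n}_+$.

*Step 3: the monotone union argument.* Let $D_j\subset\mathbb R^{2n}_+$ be the closed half-disc of radius $j$, and let $(K_j)$ be a compact exhaustion of $Q$. Given an open embedding $\phi_j:\mathbb R^{2n}_+\to Q$, choose another one, $\psi$, whose image contains $\phi_j(D_{j+1})\cup K_j$. By the disc theorem for half-discs, $\psi^{-1}\phi_j|_{D_j}$ extends to a diffeomorphism $\eta$ of $\mathbb R^{2n}_+$. Reparametrizing $\psi\eta$ radially outside $D_j$ gives an open embedding $\phi_{j+1}$ that equals $\phi_j$ on $D_j$ and satisfies $\phi_{j+1}(D_{j+1})\supset K_j$. The limit of the $\phi_j$ is a diffeomorphism $\mathbb R^{2n}_+\to Q$. ∎

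## 6. The ends of $N$

Put $W_i=\overline V\setminus\zeta_{p_i}$. When measuring distances, we identify points of $\overline V$ with their images in $Y$. Define a $\theta_i$-invariant function on $W_i$ by
$$\rho_i(y)=\sup_{\gamma\in\Gamma}d(\gamma y,\gamma p_i).$$

**Lemma 6.1.** *The function $\rho_i$ tends to $0$ at infinity in $W_i/\langle\theta_i\rangle$.*

*Proof.* Suppose $y_k$ leaves every compact subset of the quotient, while $d(\gamma_ky_k,\gamma_kp_i)\ge\varepsilon>0$. After passing to a subsequence, there is a parabolic point $q$ with $\gamma_kp_i\ne q$ for all $k$.

By (H2), we may replace $(\gamma_k,y_k)$ by $(\gamma_k\theta_i^{-t_k},\theta_i^{t_k}y_k)$ so that $\gamma_k^{-1}q$ stays away from $p_i$. We still have $y_k\to p_i$ in $Y$. By continuity, $(\gamma_k)$ has no constant subsequence, so we may assume $\gamma_k\to(a,b)$.

By (H2), $\gamma_k^{-1}q\to b$, so $b\ne p_i$. By (4.2), both $\gamma_ky_k$ and $\gamma_kp_i$ tend to $a$, a contradiction. ∎

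By (H4), there is $\varepsilon_0>0$ such that the endpoints of any line passing within $R_0$ of $o$ are at $d$-distance at least $\varepsilon_0$. By (H3), every line has a translate of this kind. Thus
$$\sup_\gamma d(\gamma a,\gamma b)\ge\varepsilon_0\qquad\text{for distinct }a,b\in\Lambda. \tag{6.1}$$

Using Proposition 5.1, let $E_i\subset W_i$ be the preimage of $S^1\times\{x\in\mathbb R^{2n}_+:|x|\ge T\}$. Take $T$ so large that $\rho_i<\varepsilon_0/2$ on $E_i$.

By (6.1), $E_i\subset\Omega$. If $E_i$ meets $\gamma E_j$, the triangle inequality and (6.1) give $p_i=\gamma p_j$. Then $i=j$ and $\gamma\in\langle\theta_i\rangle$. So the natural map
$$\bigsqcup_iE_i/\langle\theta_i\rangle\longrightarrow N$$
is injective. It is proper by Lemma 6.1, because $\sup_\gamma d(\gamma y,\Lambda)\le\rho_i(y)$. Its image therefore consists of $m$ disjoint closed cusps, each diffeomorphic to $S^1\times D^{2n-1}\times[0,\infty)$.

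Let $\Omega'=\Omega\setminus\bigcup_i\Gamma\operatorname{int}E_i$, with interiors taken in $\overline V$.

**Proposition 6.2.** *$\Omega'/\Gamma$ is compact.*

*Proof.* Choose compact sets $K_i\subset W_i$ with $W_i\setminus\operatorname{int}E_i=\langle\theta_i\rangle K_i$. Choose $\varepsilon>0$ so that $2\varepsilon<\varepsilon_0$, so that $2\varepsilon<d(K_i,p_i)$ for all $i$, and so that $Y$ has three points at mutual distances greater than $2\varepsilon$. Put
$$G(y)=\{w\in Y:d(w,y)\ge\varepsilon\}.$$
This set contains two of the three points, so its diameter exceeds $2\varepsilon$.

*Claim.* There is $\eta>0$ such that, for every $y\in\Omega'$ with $d(y,\Lambda)<\eta$, some $g\in\Gamma$ satisfies
$$gG(y)\subset G(gy),\qquad \operatorname{diam}gG(y)<\varepsilon. \tag{6.2}$$

If not, there are counterexamples $y_k\to a\in\Lambda$. For large $k$, $G(y_k)$ lies in the compact set $G'=\{w:d(w,a)\ge\varepsilon/2\}$.

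Suppose $a$ is not parabolic. By (H3), a line ending at $a$ passes within $R_0$ of points $g_j^{-1}o$ tending to $a$. Pass to a subsequence so that $g_j\to(c,a)$ and $g_ja\to c'$. The image under $g_j$ of the other endpoint tends to $c$, so $d(c,c')\ge\varepsilon_0$. By (4.2), we can fix $j$ so that $g_jG'$ is within $\varepsilon/3$ of $c$ and $g_ja$ is within $\varepsilon/3$ of $c'$. Then $g_j$ satisfies (6.2) for $y_k$ when $k$ is large.

Suppose instead that $a=hp_i$. Choose $g_k=\theta_i^{t_k}h^{-1}$ with $g_ky_k\in K_i$. Since $h^{-1}y_k\to p_i$, we have $|t_k|\to\infty$. Hence $g_k\to p_i$ uniformly on $G'$, and $g_k$ satisfies (6.2) for $y_k$ when $k$ is large. Both cases give a contradiction, which proves the claim.

Now suppose that an entire orbit $\Gamma y\subset\Omega'$ lies at distance less than $\eta$ from $\Lambda$. Apply the claim repeatedly to get $y_0=y$ and $y_{j+1}=g_jy_j$. Put $h_j=g_{j-1}\cdots g_0$.

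For $l<j$, the set $h_jh_l^{-1}G(y_l)$ lies in $G(y_j)$ and has diameter less than $\varepsilon$. So the $h_j$ are distinct, and
$$d(h_jw,h_jy)\ge\varepsilon\qquad\text{for all }w\in G(y).$$
Pass to a subsequence with $h_j\to(a,b)$, and choose $w\in G(y)\setminus\{b\}$. By (4.2), both $h_jw$ and $h_jy$ tend to $a$, a contradiction.

Thus every orbit in $\Omega'$ meets the compact set $\{y\in\Omega':d(y,\Lambda)\ge\eta\}$. ∎

**Proof of Theorem A, parts 1 and 2.** Part 1 is now proved. The inversion $x\mapsto x/|x|^2$ identifies each cusp with the product of $S^1$ and a closed half-disc minus its centre. Adding the missing circle to each cusp gives a compact smooth manifold $\overline N$ with interior $M$. The compact part $\Omega'/\Gamma$ is obtained from $\overline N$ by removing open half-tubular neighbourhoods of these boundary circles, so it is homeomorphic to $\overline N$. ∎

## 7. Handlebodies

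Let $\Gamma$ be free of rank $r$. The manifold $\overline N$ is orientable and aspherical. If $n=1$, it is irreducible, because its interior is covered by $\mathbb R^3$. A compact orientable irreducible $3$-manifold with nontrivial free fundamental group is a handlebody [He, Theorem 5.2].

Since $n$ is odd, we may now assume $n\ge3$. Let $Z=\bigcup_{a\in\Lambda}Z_a$. This is a closed cone, and $V\setminus Z$ is homotopy equivalent to $\Omega\cap\mathbb S$.

**Lemma 7.1.** *If $V\setminus Z$ is connected and simply connected, then $\overline N\cong\natural^r(S^1\times D^{2n})$.*

*Proof.* The hypothesis says that $\partial N=(\Omega\cap\mathbb S)/\Gamma$ is connected and that $\pi_1(\partial N)\to\Gamma$ is an isomorphism. The same holds for $\partial\overline N$, since the added circles have codimension at least $5$ in it.

Embed in $M$ a wedge of circles representing a basis of $\Gamma$. Let $H\cong\natural^r(S^1\times D^{2n})$ be a regular neighbourhood, and put $K=\overline N\setminus\operatorname{int}H$. The inclusion $H\subset\overline N$ is a homotopy equivalence. By general position, $\partial H$ and $K$ also have fundamental group $\Gamma$ under inclusion.

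Excision gives $H_*(K,\partial H;\mathbb Z\Gamma)=0$. Poincaré–Lefschetz duality then gives $H_*(K,\partial\overline N;\mathbb Z\Gamma)=0$. So $K$ is an $h$-cobordism of dimension at least $7$. The Whitehead group of a free group vanishes [St], so $K$ is a product by the $s$-cobordism theorem. ∎

We use the following form of general position. Let $\Delta:D^2\to V$ be smooth. The intersections of the translate $\Delta+w$ with $Z$ correspond to the fibre over $w$ of the map
$$Z\times D^2\to V,\qquad (v,t)\mapsto v-\Delta(t). \tag{7.1}$$
Its image has Hausdorff dimension at most $\dim_H\Lambda+n+3$. If $\dim_H\Lambda<n-2$, almost every translate of a disc, or of a path, therefore misses $Z$. Lemma 7.1 then applies.

The next proposition completes the proof of Theorem A. When $n=3$, the cone $Z$ can have codimension two, so general position alone is not enough.

**Proposition 7.2.** *If $L$ is positive and $n\ge3$ is odd, then $V\setminus Z$ is connected and simply connected.*

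*Proof.* **Coordinates.** Let $F(a)$ be the limit flag at $a$. Its terms of dimensions $n$ and $n+1$ are $a$ and $a^\perp$.

Fix distinct $a_0,a_\infty\in\Lambda$, and order $\Lambda\setminus\{a_\infty\}$ linearly using the cyclic order. Choose a basis $e_0,\dots,e_{2n}$ for which $F(a_\infty)$ is the ascending flag and $F(a_0)$ is the descending flag. For $a\ne a_\infty$, let $U(a)$ be the upper unitriangular matrix with $U(a)F(a)=F(a_0)$. It depends continuously on $a$, and $U(a_0)=I$.

By positivity, the signs of the basis vectors can be chosen so that
$$T=U(a')U(a)^{-1}\qquad(a<a')$$
is always totally positive, meaning that every minor not forced to vanish is positive. For finitely many points, this is the definition of a positive tuple after a unitriangular change of basis. Any third point determines the signs up to an overall sign, so one choice works for all points. We need only the inequalities
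$$T_{ij}>0\quad(i<j),\qquad T_{ik}\le T_{ij}T_{jk}\quad(i<j<k). \tag{7.2}$$
Choose the overall sign so that, for $a$ near $a_0$,
$$Z_a=\{v:\ (U(a)v)_j=0\text{ for }j<n,\ \ (U(a)v)_n\ge0\}. \tag{7.3}$$

**General position.** Put $s(a)=\sum_iU(a)_{i,i+1}$. Superdiagonal entries add under multiplication. So (7.2) gives
$$\|T-I\|\le C\big(s(a')-s(a)\big)$$
for $a<a'$ near $a_0$. Thus, near $a_0$, $U(a)$ is a Lipschitz function of the real parameter $s(a)$.

By compactness of $\Lambda$, the cone $Z$ is covered by finitely many locally Lipschitz images of subsets of $\mathbb R^{n+2}$. The same holds with $\mathbb R^{n+1}$ for the smaller cone $Z'=\bigcup_{a\in\Lambda}a$.

Since $n+3<2n+1$, almost every translate of a path misses $Z$, so $V\setminus Z$ is connected. For the same reason, almost every translate of a disc misses $Z'$. Since $n+4\le2n+1$, the area formula applied to (7.1) shows that almost every translate of a disc meets $Z$ at only finitely many parameter values.

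It therefore suffices to show that each $v\in Z\setminus Z'$ has a neighbourhood $O$ such that every loop in $O\setminus Z$ contracts in $O\setminus Z$.

**A neighbourhood of $v$.** Take $a_0$ with $v\in Z_{a_0}$, so that $v_n>0$. Let $\sigma$ be the segment from $v$ to $e_{n+1}$. It lies in $Z_{a_0}\setminus\{0\}$. There is $c>0$ such that $\max(w_n,w_{n+1})\ge2c$ for all $w\in\sigma$.

Split $V=V'\oplus V''$, where
$$V'=\operatorname{span}(e_0,\dots,e_{n-2}),\qquad V''=\operatorname{span}(e_{n-1},\dots,e_{2n}).$$
Let $O=B'\times B''$, where $B'$ is a small open ball about $0$ in $V'$, and $B''$ is a small convex open neighbourhood of $\sigma$ in $V''$. The sets $Z_a\setminus\{0\}$ are disjoint. By compactness, if $O$ is small, then $\overline O$ meets $Z_a$ only for $a$ close to $a_0$.

*The projection $\overline O\cap Z\to V''$ is injective.* Suppose $w\in Z_a\cap\overline O$ and $w'\in Z_{a'}\cap\overline O$ have the same projection. If $a=a'$, then $w-w'\in V'\cap a^\perp=0$. If $a<a'$, put $y=U(a)w$. Since $U(a')$ preserves $V'$, (7.3) gives
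$$0=(U(a')w')_{n-1}=(Ty)_{n-1}=\sum_{k\ge n}T_{n-1,k}\,y_k.$$
Here $y$ is bounded, $y_n\ge0$, and $y_j\ge c$ for some $j\in\{n,n+1\}$. By (7.2), the sum is at least
$$T_{n-1,j}\Big(c-\sum_{k>j}T_{jk}|y_k|\Big).$$
This is positive because $T$ is close to $I$, a contradiction.

*The projection misses points arbitrarily close to $\sigma$.* Suppose $w$ projects to $e_{n+1}+\varepsilon e_{n-1}$, with $\varepsilon>0$. Then
$$(U(a)w)_{n-1}=\varepsilon+U(a)_{n-1,n+1}.$$
The matrix $U(a)$ is the identity, a totally positive matrix $T$, or the inverse of one. In each case the last entry is nonnegative, because
$$(T^{-1})_{n-1,n+1}=T_{n-1,n}T_{n,n+1}-T_{n-1,n+1}\ge0.$$
By (7.3), $w\notin\overline O\cap Z$.

*Conclusion.* By compactness and injectivity, $\overline O\cap Z$ is the graph of a continuous $V'$-valued map, which vanishes on $\sigma$. Shrink $B''$ so that this map takes values in $\frac12\overline{B'}$. Then $O\cap Z$ is a graph over a relatively closed proper subset $K\subset B''$. Extend the map to $B''$ by Tietze's theorem, and straighten its graph by a fibre-preserving homeomorphism. This gives
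$$O\setminus Z\cong(B'\times B'')\setminus(\{0\}\times K).$$
Since $\dim B'=n-1\ge2$, any loop in this space can be pushed off $\{0\}\times B''$. As $B''$ is convex, the loop can then be moved into a fibre $B'\times\{b\}$ with $b\notin K$, where it contracts. ∎

## 8. Cusped examples

**Proof of Theorem C.** We use the strip cocycles of [DGK2, Z, BZ], allowing the arcs to end in cusps. Properness will follow from Theorem B.

Take $V=\operatorname{Sym}^{2n}\mathbb R^2$. This representation is positive, hence admissible. For $x\in\mathbb R^2$ and distinct $a,b\in\mathbb{RP}^1$, put
$$\psi_{a,b}(x)=\frac{\det(x,a)\det(x,b)}{\det(a,b)}.$$
This is a quadratic form in $x$ of discriminant $1$. It has one fixed sign on the left of the oriented geodesic from $b$ to $a$, and the opposite sign on the right. By equivariance, $\nu(a,b)$ is a constant multiple of $(ab/\det(a,b))^n$. Hence
$$\langle x^{2n},\nu(a,b)\rangle=c\,\psi_{a,b}(x)^n$$
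for a constant $c\ne0$.

Cut $\mathbb H^2/\Gamma$ into a disc along finitely many disjoint properly embedded geodesics. Call their lifts *edges*. For each edge, choose vectors in $\mathbb R^2$ representing its two endpoints, equivariantly and up to sign. To a crossing of an edge with endpoint $x$ on the left and $y$ on the right, assign the vector $x^{2n}-y^{2n}$.

Fix a complementary tile. Let $u_\gamma$ be the sum of these vectors along a path from that tile to its image under $\gamma$. Then $u$ is a cocycle. Since $n$ is odd, for one orientation of $V$ we have
$$\alpha(\gamma)=|c|\sum\big(|\psi_{\gamma^+,\gamma^-}(x)|^n+|\psi_{\gamma^+,\gamma^-}(y)|^n\big).$$
The sum runs over the edges crossed by one period of the axis of $\gamma$ in $\mathbb H^2$.

Two consecutive edges have at least three distinct endpoints, and there are finitely many orbits of such pairs. A quadratic form of discriminant $1$ cannot be arbitrarily small on three fixed pairwise independent vectors. So each pair of consecutive edges contributes at least a fixed positive amount.

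Thus $\alpha(\gamma)$ is at least a positive constant times the number of edges crossed. This number is the cyclically reduced word length of $\gamma$ in the dual basis, and it tends to infinity with $\ell(\gamma)$. By Theorem B, the action is proper. ∎
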